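\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thm}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{remark}{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\HH}{\mathcal H}
\newcommand{\sd}{\overline{\mathscr{SD}}}
\newcommand{\SD}{\mathcal{SD}_d}
\newcommand{\ST}{\overline{\mathcal{ST}}}
\newcommand{\n}{\mathbf n}
\newcommand{\m}{\mathbf m}
\newcommand{\z}{\mathbf 0}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Maps}{Maps}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Met}{Met}
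\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator*{\colim}{colim}

\title{The harmonic compactification acts on loop space chains exactly over $\Q$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed, connected, oriented manifold of dimension at least two, with any fundamental group. We show that the PROP of chains on the harmonic compactification of moduli space acts, up to coherent homotopy, on the rational chains of the free loop space $LM$. Each cell acts by the geodesic construction of Poirier and Rounds, corrected along the boundary of the cell. We also show that no action extending the usual string topology operations exists over a ring in which some prime is not invertible. In particular, there is none over $\Z$.
\end{abstract}

\maketitle

\section*{Introduction}

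The free loop space $LM$ of a closed oriented $d$-manifold $M$ carries operations which intersect families of loops, cut them, and reconnect the pieces. The first was the loop product of Chas and Sullivan \cite{CS}. Cohen and Godin \cite{CG} attached an operation
\[ H_*(LM^k)\longrightarrow H_{*-\chi d}(LM^\ell),\qquad \chi=2g-2+k+\ell, \]
to each Sullivan chord diagram of genus $g$ with $k$ inputs and $\ell$ outputs. Godin \cite{Go} obtained operations from all the homology of the open moduli space of Riemann surfaces. Bianchi \cite{Bi} has recently constructed a coherent chain-level action of the open moduli space over any ring.

Sullivan proposed that a \emph{compactification} of moduli space should act on chains \cite{Su}. The natural candidate is B\"odigheimer's harmonic compactification. It is homotopy equivalent to the space $\sd$ of Sullivan diagrams \cite[Proposition 5.1]{EK}. Poirier and Rounds \cite{PR} constructed a chain map
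\[ \mathcal{ST}\colon \mathcal C_*(\overline{SD})\otimes C_*(LM^k)\longrightarrow C_{*-\chi d}(LM^\ell) \]
on a space $\overline{SD}$ of string diagrams, of which $\sd$ is a quotient. Their map does not descend to the quotient at the chain level, and they prove compatibility with gluing only for $H_0$. They state as their goal a chain-level action of the compactification which respects gluing. Drummond-Cole, Poirier and Rounds \cite{DPR} enlarged the space of diagrams and announced that their operations pass to a quotient, conjectured to be the harmonic compactification. They deferred the question of gluing.

When $M$ is simply connected there is an algebraic route. Sullivan diagrams act on the Hochschild complex of a strict Frobenius model of $M$, which computes $H^*(LM;\Q)$ \cite{TZ,WW}. For other fundamental groups this complex need not compute the cohomology of $LM$. In a related direction, Naef and Willwacher \cite{NW} have recently built a rational homotopy Frobenius structure on the cohomology of any parallelized manifold of dimension at least two.

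We determine the rings over which the compactified action exists. Let $\SD$ be the dg PROP of chains on $\sd$, twisted by the usual orientation line $o$, which lies in degree $-\chi d$. Call an action of $\SD$ \emph{geometric} if each Sullivan chord diagram acts by its Cohen--Godin operation, compatibly with the symmetries of the diagram. Precise definitions are in Section \ref{actions}. Here is our main result.

\begin{thm}
Let $M$ be a closed, connected, oriented Riemannian manifold of dimension $d\ge2$, and let $R$ be a commutative ring. There is a geometric action of $\SD$ on $C_*(LM;R)$ if and only if $R$ is a $\Q$-algebra.

In that case the action can be chosen so that it is represented by chain maps
\[ \ST\colon \mathcal C_*\big(\sd(k,\ell);o\big)\otimes C_*(LM^k)\longrightarrow C_*(LM^\ell) \]
which are given on every cell by the Poirier--Rounds formula, plus terms carried by the boundary of that cell.
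\end{thm}

The second assertion is made precise in Theorem \ref{cells}. It follows from the first that $H_*(LM;\Q)$ is an algebra over the whole PROP $H_*(\sd;o)$.

The paper is organized as follows. In Section 1 we describe $\sd$ and the PROP $\SD$.

In Section 2 we build a dg category containing all operations of the form ``multiply by a cochain supported on a diagonal, then reconnect''. It acts strictly on chains. What remains is to choose the cochains coherently.

At the boundary of moduli space the intersections have an excess bundle $H\otimes TM$, where $H$ is the first cohomology of a collapsed subsurface. In Section 3 we show that rationally its Euler class depends only on $\dim H$, coherently in $H$.

In Section 4 we deduce a coherent choice of cochains, and hence the action. In Section 5 we identify the resulting operations with those of \cite{PR} and \cite{CG}.

In Section 6 we prove non-existence. For each prime $q$, two $\Z/q$-symmetric chord diagrams with different equivariant Euler classes degenerate symmetrically to the same point of $\sd$.

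Two questions remain open. The non-existence result also holds for $d=1$, but we do not know whether our construction has an analogue for $S^1$ over $\Q$; compare the obstruction in \cite{JF}. We also do not compare our higher operations on the open moduli space with those of \cite{Go} or \cite{Bi}.

Several ideas are borrowed. The use of short geodesics comes from \cite{Su,PR}. The strict model for gluing is Wahl's \cite{Wa}, and cosimplicial spaces of Moore loops were used in string topology by Irie \cite{Ir}. The flat case of Lemma \ref{euler} is essentially the vanishing of the square of the Pfaffian form \cite{BHP,BH}. Lemma \ref{free} rests on the classical ``center kills'' argument for affine groups; see \cite{NS}.

\section{The space of Sullivan diagrams}

Throughout, $M$ is a closed, connected, oriented Riemannian manifold of dimension $d\ge1$. Singular chains are normalized, cochains are regarded as chains of negative degree, and Koszul signs are suppressed. \emph{Monoidal functor} means lax symmetric monoidal functor.

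\subsection{Diagrams}

A \emph{polygon system} is a closed oriented $1$-manifold $|A|$ with a finite set $A$ of vertices meeting every component. Equivalently, it is a finite set with a permutation.

\begin{definition}
A \emph{diagram} $\Sigma\colon A\to B$ between polygon systems is a compact oriented surface with disjoint boundary intervals labelled by $A\sqcup B$, up to diffeomorphism preserving orientation and labels. We require:
\begin{enumerate}
\item Every component contains an $A$-interval.
\item Let $\widehat\Sigma$ be the oriented surface obtained by attaching $\Sigma$ to $|A|\times[0,1]$ along small intervals around $A\times\{1\}$. Then its outgoing boundary $\partial\widehat\Sigma-|A|\times\{0\}$, with the $B$-intervals as vertices, is the polygon system $B$.
\end{enumerate}
The components of $\Sigma$ are called \emph{ghosts}. We write $P$ for the set of ghosts, and $A_p$, $B_p$ for the labels on the ghost $\Sigma_p$.
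\end{definition}

Diagrams $\Sigma\colon A\to B$ and $\Sigma'\colon B\to B'$ compose by gluing along the $B$-intervals. Condition (2) is preserved, because this glues the cobordisms $\widehat\Sigma$ and $\widehat\Sigma'$. We obtain a category $\D$, symmetric monoidal under disjoint union. A diagram is \emph{trivial} if each ghost is a disc with exactly one $A$-interval. Trivial diagrams form a symmetric monoidal subcategory $\D^0$.

For a finite-dimensional real vector space $W$, consider the graded line
\[ o(W)=H^*\big(W\otimes\R^d,\;W\otimes\R^d-0;\;R\big). \]
Put $o_\Sigma=o(H^1(\Sigma,A;\R))$ and $\chi_\Sigma=\dim H^1(\Sigma,A;\R)$. The number $\chi_\Sigma$ is minus the Euler characteristic of $\widehat\Sigma$. The exact sequences
\begin{equation}\label{ses}
0\to H^1(\Sigma',B)\to H^1(\Sigma'\Sigma,A)\to H^1(\Sigma,A)\to0
\end{equation}
give isomorphisms $o_{\Sigma'}\otimes o_\Sigma\to o_{\Sigma'\Sigma}$. So $\D_d(A,B)=\bigoplus_\Sigma o_\Sigma$ defines a graded symmetric monoidal category $\D_d$.

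\subsection{The space $\sd$}

Let $[n]$ be the polygon with edges $0,\dots,n$ in cyclic order. An order-preserving map $\alpha\colon[n]\to[m]$ determines the trivial diagram in which the $j$-th edge of $[m]$ runs along the edges $\alpha^{-1}(j)$. For $\n=(n_1,\dots,n_k)$ we also write $\n$ for $[n_1]\sqcup\dots\sqcup[n_k]$, and we put $\Delta^\n=\prod\Delta^{n_i}$.

\begin{definition}
The space $\sd(k,\ell)$ is the realization of the $k$-fold simplicial set $\n\mapsto\D(\n,\z)$, where $\z$ consists of $\ell$ copies of $[0]$. The lines $o_\Sigma$ form a local system $o$ on it.
\end{definition}

A point consists of $k$ based circles of length one, ghosts attached at finitely many points, and a marking on each of the $\ell$ outputs. When two attaching points collide, their ghosts are joined by a band. This is the usual space of Sullivan diagrams \cite{WW,EK,BE}. Each topological type of $\widehat\Sigma$ contributes a finite complex. A string diagram of \cite{PR} determines a point of $\sd$ by thickening its chords to ghosts.

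\subsection{Gluing}

Let $\mathcal X$ be a symmetric monoidal dg category with a symmetric monoidal functor $\D^0\to\mathcal X$ which is the identity on objects. Then $\mathcal X(\n,\m)$ is simplicial in $\n$ and cosimplicial in $\m$. Write $N_\n$ for the quotient by degeneracies, shifted up by $\sum n_i$. Write $N^\m$ for the common kernel of the codegeneracies, shifted down by $\sum m_j$. For a monoidal dg functor $\Phi$ from $\mathcal X$ to complexes, form the total complexes
\[ \Tot\mathcal X(k,\ell)=\prod_{\m\in\mathbb N^\ell}N^\m\bigoplus_{\n\in\mathbb N^k}N_\n\,\mathcal X(\n,\m),\qquad
\Tot\Phi(k)=\prod_{\n\in\mathbb N^k}N^\n\Phi(\n). \]
Matrix multiplication makes $\Tot\mathcal X$ a dg PROP, and $\Tot\Phi$ a monoidal dg functor on it.

\begin{definition}
The \emph{PROP of Sullivan diagrams} is $\SD=\Tot\D_d$.
\end{definition}

The component $\m$ records extra points on the outputs, and composition attaches the ghosts of the next diagram at those points. Up to the twist and the exchange of inputs with outputs, this is the part of Wahl's complex of formal operations \cite{Wa} which respects the order of the output vertices.

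\begin{lemma}\label{tot}
\begin{enumerate}
\item $\Tot$ preserves surjective quasi-isomorphisms.
\item If $\Phi$ sends simplicial operators to quasi-isomorphisms, then $\Tot\Phi(k)\to\Phi(\z)$ is a quasi-isomorphism.
\item The projection $\SD(k,\ell)\to\mathcal C_*(\sd(k,\ell);o)$ onto the component $\m=\z$ is a quasi-isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
Normalization is exact. A total complex of acyclic complexes is acyclic when sums are used in simplicial directions and products in cosimplicial ones. This gives (1). It also gives (2), since $N^\n\Phi(\n)$ is then acyclic for $\n\ne\z$.

For (3), consider the map $|\D(\bullet,\m)|\to|\D(\bullet,\z)|$ which forgets the extra points. Its fibre over a Sullivan diagram is a product over the outputs. The $j$-th factor is the space of weakly increasing $m_j$-tuples in $[0,l_j]$, where $l_j\ge0$ is the length of that output. A map of finite complexes whose fibres are products of simplices is a homotopy equivalence. So all operators in $\m$ induce quasi-isomorphisms, and the argument for (2) applies.
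\end{proof}

\subsection{Actions}\label{actions}

\begin{definition}
An \emph{action} of $\SD$ on $C_*(LM;R)$ consists of:
\begin{enumerate}
\item a quasi-isomorphism of dg PROPs $\mathcal P\to\SD$;
\item a monoidal dg functor $\mathbf C$ from $\mathcal P$ to complexes;
\item quasi-isomorphisms $C_*(LM^k;R)\to\mathbf C(k)$ which commute with permutations and cross products.
\end{enumerate}
\end{definition}

This is the homotopy-invariant form of a field theory in the sense of Costello \cite{Co}.

Call $x\in\sd(k,\ell)$ a \emph{chord diagram} if $\widehat\Sigma$ is connected and all ghosts are discs. These are the reduced Sullivan chord diagrams of \cite{CG}. Let $G\subset\mathfrak S_k\times\mathfrak S_\ell$ fix $x$ and an integral generator of $o_x$. Then $x$ defines a morphism $R\to\mathcal P(k,\ell)$ of degree $-\chi d$ in the derived category of $R[G]$. An action therefore gives a map on Borel homology,
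\begin{equation}\label{eqop}
H^G_*(LM^k;R)\longrightarrow H^G_{*-\chi d}(LM^\ell;R).
\end{equation}
The Cohen--Godin construction gives another such map, $\mu^G_x$. Let $Z_x\subset LM^k$ be the preimage of the diagonal $M^P\subset M^A$ under evaluation at the attaching points. One caps with the pulled-back equivariant Thom class of $M^P$, retracts a tubular neighborhood onto $Z_x$, and reads off the output loops.

\begin{definition}
An action is \emph{geometric} if \eqref{eqop} equals $\pm\mu^G_x$ for all such $x$ and $G$.
\end{definition}

\section{The local string topology construction}

In Sections 2--5 the coefficient ring is $\Q$.

\subsection{Cochains with supports}

Let $\A(X)$ be Sullivan's commutative dg algebra of polynomial forms on the singular simplices of $X$. For $Z\subset X$ closed, put
\[ \A(X|Z)=\colim_{O\supset Z\text{ open}}\{a\in\A(O)\mid a\text{ vanishes near every point of }O-Z\}. \]
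By the small simplices theorem and excision, its cohomology is $H^*(X,X-Z)$. There are products $\A(X|Z)\otimes\A(X|Z')\to\A(X|Z\cap Z')$.

For $Y\subset X$ closed, the restriction $\A(X|Z)\to\A(Y|Y\cap Z)$ is surjective. Indeed, first extend a form by zero to the simplices subordinate to a suitable open cover of $O-Z$. Then use that polynomial forms extend from any simplicial subset.

\subsection{A model for chains}

By a \emph{presheaf} we mean a presheaf on the category of nonempty compact convex polytopes $S$ and affine maps. For a presheaf of complexes $\mathcal G$, let $\Sing\mathcal G=\bigoplus_nN_n\mathcal G(\Delta^n)$. The shuffle map makes $\Sing$ a monoidal functor.

Call a presheaf of sets $X$ \emph{contractible} if there are a point $x_0\in X(\Delta^0)$ and a natural map $X(S)\to X(S\times[0,1])$ which restricts to $x_0$ at one end and to the identity at the other. The prism operator then gives $\Sing\Q[X]\simeq\Q$.

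\begin{lemma}\label{small}
Suppose that every homology class of $\mathcal G(\Delta^n)$ restricts to zero on all sufficiently small affine simplices in $\Delta^n$. Then $\Sing\mathcal G$ is acyclic.
\end{lemma}

\begin{proof}
Filtering by $n$, it suffices to show that each simplicial vector space $H_j\mathcal G(\Delta^\bullet)$ is acyclic. Barycentric subdivision and its chain homotopy to the identity are linear combinations of affine maps, so they act on the associated unnormalized complex. Every element is killed by a power of the subdivision.
\end{proof}

For a space $Y$, sheafify $U\mapsto\A(U)\otimes\Q[\Maps(U,Y)]$ on the open subsets of $S$. Let $\A[Y](S)$ be the complex of global sections, and put $C(Y)=\Sing\A[Y]$.

Let $\tau\in\A(Y|Z)$ and let $O\supset Z$ be open. Send a local generator $[\phi]$ to $\phi^*\tau\,[\phi]$ near $\phi^{-1}(Z)$, and to zero off $\phi^{-1}(Z)$. These rules agree on the overlap, so they define a map $\tau\cdot\colon C(Y)\to C(O)$.

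\begin{lemma}\label{cap}
The natural monoidal map $C_*(Y)\to C(Y)$ is a quasi-isomorphism. If $\tau$ is a cocycle, then $\tau\cdot$ induces the cap product with its class.
\end{lemma}

\begin{proof}
The map $\Q[\Maps(-,Y)]\to\A[Y]$ is a quasi-isomorphism on stalks. By the Lebesgue number lemma, Lemma \ref{small} applies to its cone.

The map $\tau\cdot$ kills $C(Y-Z)$, so it is defined on $H_*(Y,Y-Z)=H_*(O,O-Z)$. It is natural and compatible with cross products. Write the diagonal of $x$ as $\sum x'\times x''\in H_*((O,O-Z)\times O)$. Multiplying by $\tau\times1$ and projecting to the second factor gives $\tau\cdot x=\sum\langle\tau,x'\rangle x''$, where $\langle\tau,x'\rangle$ is the image of $\tau\cdot x'$ in $H_*C(\mathrm{pt})=\Q$.

If $x'$ is represented by small simplices, this image is represented in $\Sing\A$. By Stokes' theorem, integration is a chain map $\Sing\A\to\Q$, and it is inverse to the unit on homology. So $\langle\tau,x'\rangle$ is the usual pairing, and $\tau\cdot x$ is the cap product.
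\end{proof}

\subsection{Reconnecting loops}

A \emph{Moore path} is a map $[0,1]\to M$ together with a length $l\ge0$, where the map must be constant if $l=0$. Concatenation, parametrized in proportion to the lengths, is continuous and associative.

Let $L_A$ be the space of assignments of a point of $M$ to each vertex of $A$ and a connecting Moore path to each edge. It has an evaluation map $ev\colon L_A\to M^A$. It deformation retracts onto the subspace $\Maps(|A|,M)$ where all lengths are one.

For a diagram $\Sigma\colon A\to B$, put $Z_\Sigma=ev^{-1}(M^P)$. Each edge of $B$ runs along a possibly empty sequence of edges of $A$, so concatenation defines $\rho_\Sigma\colon Z_\Sigma\to L_B$. We have $Z_{\Sigma'\Sigma}=\rho_\Sigma^{-1}(Z_{\Sigma'})$ and $\rho_{\Sigma'\Sigma}=\rho_{\Sigma'}\rho_\Sigma$. If $\Sigma$ is trivial, then $Z_\Sigma=L_A$ and $\rho_\Sigma$ is a homotopy equivalence.

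\begin{definition}
A \emph{reconnection} of $\Sigma$ over $S$ consists of:
\begin{enumerate}
\item a germ along $S\times Z_\Sigma$ of a continuous map $f\colon S\times L_A\to L_B$ extending $\rho_\Sigma$;
\item a germ along $S\times M^P$ of a smooth map $\bar f\colon S\times M^A\to M^B$ with $ev\circ f=\bar f\circ ev$.
\end{enumerate}
We require the derivative of $\bar f(u,-)$ at each point of $M^P$ to be $\bigoplus_p\lambda_p(u)\otimes\mathrm{id}_{TM}$, for some smooth maps $\lambda_p\colon S\to\Hom(\R^{A_p},\R^{B_p})$.
\end{definition}

Each $\lambda_p$ necessarily sends the constant vector $1$ to $1$. Reconnections compose, and so do their matrices $\lambda=\bigoplus\lambda_p$.

A \emph{chord presentation} $\Gamma$ of $\Sigma$ is a decomposition into one disc around each $A$-interval and a set $E$ of bands, with every $B$-interval on one of the discs. One exists because each ghost meets $A$. The bands are the chords of \cite{PR}. We order and orient them, so that $H^1(\Sigma,A)=\R^E$.

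Near $Z_\Sigma$, map each chord to the short geodesic between its endpoints, with its Riemannian length as Moore length. Following the outputs defines the \emph{geodesic reconnection} $f_\Gamma$.

\begin{lemma}\label{contr}
The presheaf of reconnections of $\Sigma$ is contractible, by a contraction which interpolates the matrices $\lambda$ linearly.
\end{lemma}

\begin{proof}
Any $f$ agrees with $f_\Gamma$ on $S\times Z_\Sigma$. Near that set, their paths are therefore pointwise closer than the injectivity radius. Interpolate pointwise along short geodesics, and interpolate the lengths linearly. On the diagonal of $M\times M$, geodesic interpolation has derivative $(v,w)\mapsto(1-t)v+tw$.
\end{proof}

\subsection{The category of local operations}

Let $D_\Sigma\to[0,1]$ be the deformation to the normal cone of $M^P\subset M^A$. This manifold contains $M^P\times[0,1]$. Its fibre over $t>0$ is $M^A$, and its fibre over $0$ is the normal bundle
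\[ N_\Sigma=\prod_p(\R^{A_p}/\R)\otimes TM. \]
The construction is functorial for smooth maps of pairs, which act over $0$ by their normal derivatives. For $I=\{0\}$, $\{1\}$ or $[0,1]$, let $D^I_\Sigma$ be the part over $I$.

\begin{definition}
Put
\[ T^I_\Sigma(S)=\bigoplus_f\A\big(S\times D^I_\Sigma\,\big|\,S\times M^P\times I\big), \]
where $f$ runs over the reconnections of $\Sigma$ over $S$. Let $T^I_\Sigma$ be $\Sing$ of this presheaf.
\end{definition}

The identity of $M^A$ induces a map $D_{\Sigma'\Sigma}\to D_\Sigma$, and $\bar f$ induces a germ $S\times D_{\Sigma'\Sigma}\to S\times D_{\Sigma'}$. Pulling back along these, define
\[ (f',\tau')\circ(f,\tau)=(f'f,\ \bar f^*\tau'\cdot\tau). \]
Let $P'$ and $P''$ be the sets of ghosts of $\Sigma'$ and $\Sigma'\Sigma$. The product has the required support because $M^P\cap\bar f^{-1}(M^{P'})=M^{P''}$, and the same identity holds for tangent spaces. For a disjoint union, likewise multiply the two pullbacks.

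The complexes $T^I(A,B)=\bigoplus_\Sigma T^I_\Sigma$ form a symmetric monoidal dg category. Indeed, the two sides of each axiom are products of the same pullbacks in a commutative algebra. The restriction
\begin{equation}\label{dnc}
T^{[0,1]}\longrightarrow T^0
\end{equation}
is surjective, and it is a quasi-isomorphism by the Thom isomorphism.

\begin{prop}\label{local}
The assignment $A\mapsto C(L_A)$ extends to a monoidal dg functor on $T^1$.
\end{prop}

\begin{proof}
Let $(f,\tau)\in T^1_\Sigma(S)$, and let $\phi\colon U\to L_A$ be a map on an open subset of $S$. Put $\tilde\phi(u)=(u,\phi(u))$. Define
\[ (f,\tau)[\phi]=(ev\,\tilde\phi)^*\tau\;[f\tilde\phi] \]
near $\phi^{-1}(Z_\Sigma)$, and define it to be zero off that set. The two rules agree on the overlap. Extending $\A$-linearly gives a pairing $T^1_\Sigma(S)\otimes\A[L_A](S)\to\A[L_B](S)$, natural in $S$. It respects composition and disjoint union by their definitions. Apply $\Sing$.
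\end{proof}

\section{The Euler class of the excess bundle}

\subsection{An algebra of Thom classes}

Let $W$ be a smooth real vector bundle of rank $r$ over a polytope $S$. Consider the contractible simplicial set whose $n$-simplices are the $(n+1)$-tuples of unordered frames of $W$, and let $\Fr(W)$ be its chain complex. Put
\[ \Theta(W)=\Fr(W)\otimes t_{\le rd}\,\A(W\otimes TM\,|\,S\times M), \]
where $t_{\le j}$ is the canonical truncation to cohomological degrees at most $j$. By the Thom isomorphism there is a natural quasi-isomorphism $\Theta(W)\to o(W)$. Unions of frames and products of cochains make $\Theta$ monoidal under direct sum, and $\Theta(0)=\Q$.

\begin{definition}
Let $H$ run over the groupoid of finite-dimensional \emph{rational} vector spaces, and take $S$ to be a point. Put
\[ \HH=\colim_H\Theta(H_\R),\qquad \HH_0=\colim_Ho(H_\R). \]
\end{definition}

These are commutative dg algebras, graded by the \emph{weight} $\dim H$. There is a projection $\pi\colon\HH\to\HH_0$. If $d$ is even, then $\HH_0=\Q[t]$, with $t$ of weight one and cohomological degree $d$. If $d$ is odd, a reflection acts on $o(H_\R)$ by $-1$, so $\HH_0=\Q$.

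The augmentation of $\Fr$ and restriction to the zero section give an algebra map
\[ \epsilon\colon\HH\longrightarrow\A(M). \]
We will show that $\epsilon$ factors through $\pi$ up to homotopy.

\subsection{The Euler form}

Let $\Met(H)$ be the space of inner products $g$ on $H_\R$, and put $\omega=g^{-1}dg$. Give the trivial bundle $H_\R$ over $\Met(H)$ its tautological metric and the metric connection $d+\frac12\omega$. Its curvature is $-\frac14\omega^2$. These data are natural in $H$ and compatible with direct sums. Give $TM$ its Levi-Civita connection, with curvature $\Omega_M$ and Euler form $e$. Euler forms of bundles of odd rank are zero by convention.

\begin{lemma}\label{euler}
Let $d\ge2$ and $b=\dim H>0$. The Euler form of $H\otimes TM$ on $\Met(H)\times M$ is the pullback of $e^b$ from $M$.
\end{lemma}

\begin{proof}
If $bd$ is odd, both forms vanish. Otherwise the Euler form is obtained, up to the usual constant, by substituting the curvatures into
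\[ \Psi(X,Y)=\Pf(X\otimes1+1\otimes Y),\qquad X\in\mathfrak{so}(b),\ Y\in\mathfrak{so}(d). \]
Under $O(b)$ this polynomial transforms by $\det^d$. The $O(b)$-invariant polynomials in $X$ are generated by the $\tr X^{2j}$. These vanish on $-\frac14\omega^2$, because a positive even power of a matrix of $1$-forms has trace zero.

If $d$ is even, $\Psi$ is invariant. We may therefore set $X=0$, and $\Psi(0,Y)=\Pf(Y)^b$.

If $d$ is odd and $b$ is even, then $\Psi=\Pf(X)\Psi'(X,Y)$, where $\Psi'$ is invariant and homogeneous of degree $b(d-1)/2$. Again we may set $X=0$ in $\Psi'$. But $\Psi'(0,\Omega_M)$ is a form on $M$ of degree $b(d-1)\ge2d-2>d$, so it is zero.
\end{proof}

This is the only place where we use $d\ge2$.

\subsection{The factorization}

We work in the model category of unbounded commutative dg algebras \cite{Hi}. Let $\mathfrak c$ be the Harrison Lie coalgebra of the positive weight part of $\HH$. Its cobar construction is a weight-graded cofibrant resolution $\widetilde\HH\to\HH$. By adjoining free generators of positive weight, factor $\pi$ as
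\[ \widetilde\HH\hookrightarrow K\xrightarrow{\ \simeq\ }\HH_0. \]
The inclusion is a cofibration, and $K$ is a semifree $\widetilde\HH$-module.

\begin{prop}\label{factor}
If $d\ge2$, then $\epsilon\colon\widetilde\HH\to\A(M)$ extends to an algebra map $K\to\A(M)$.
\end{prop}

\begin{proof}
Let $\epsilon_0\colon\HH_0\to\A(M)$ send $t$ to an Euler cocycle if $d$ is even, and be the unit if $d$ is odd. The map $\epsilon_0\pi$ extends over $K$. By homotopy extension, it suffices to show $\epsilon\simeq\epsilon_0\pi$.

\emph{Over $\R$.} Write $Y=H\otimes TM$. There are quasi-isomorphisms, natural and monoidal in $H$,
\begin{multline*}
\A(Y|M)_\R\longleftarrow\A_M(Y)_\R\longrightarrow\A^\infty_c(Y)\longleftarrow\Omega_c(Y)\\
\longrightarrow\Omega_{rd}(Y)\longleftarrow C^\infty_*(\Met H;\R)\otimes o(H_\R).
\end{multline*}
Here $\A_M(Y)$ consists of the forms on all of $Y$ which vanish near every point off the zero section. The complex $\A^\infty_c(Y)$ consists of the smooth forms on smooth singular simplices which vanish near every point outside some compact set. The complexes $\Omega_c$ and $\Omega_{rd}$ consist of de Rham forms with compact support and with rapid decay.

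The last arrow integrates the Mathai--Quillen Thom form on $\Met(H)\times Y$ over smooth chains of metrics. We use the following properties of this form \cite{MQ}, \cite[\S1.6]{BGV}. It is attached naturally to an oriented Euclidean bundle with metric connection. It is closed and rapidly decaying, with fibre integral one. It is multiplicative under orthogonal sums, and it restricts to the Euler form on the zero section. The last arrow is thus a chain map by Stokes' theorem and monoidal by Fubini's theorem. It is a quasi-isomorphism because $\Met(H)$ is contractible.

Restriction to the zero section maps this zigzag to $\A(M)_\R\to\A^\infty(M)\leftarrow\Omega(M)$. Now truncate, tensor with $\Fr(H_\R)$, and take the colimit over $H$. The group $GL(H)$ acts on frames with finite stabilizers, so $\Fr(H_\R)$ is a projective resolution of $\Q$. These operations therefore preserve quasi-isomorphisms.

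We obtain a zigzag of quasi-isomorphisms from $\epsilon_\R$ to an algebra map
\[ \colim_H\ \Fr(H_\R)\otimes C^\infty_*(\Met H;\R)\otimes o(H_\R)\longrightarrow\Omega(M), \]
compatible with the projections to $\HH_0\otimes\R$. By Lemma \ref{euler}, this map kills chains of positive dimension and sends a zero-simplex in weight $b$ to $e^b$. So it factors strictly through $\HH_0\otimes\R$. A map out of $\R[t]$ is determined up to homotopy by the class of the image of $t$. Hence $\epsilon$ and $\epsilon_0\pi$ are homotopic over $\R$.

\emph{Descent to $\Q$.} Consider the dg Lie algebras
\[ \mathfrak h=\Hom(\mathfrak c,\A(M))\ \subset\ \mathfrak g=\Hom(\mathfrak c,\A(M)_\R), \]
which are complete for the weight filtration. Their Maurer--Cartan elements are the algebra maps out of $\widetilde\HH$, and homotopy corresponds to gauge equivalence \cite{DP}. A $\Q$-linear retraction $\R\to\Q$ makes $\mathfrak h$ a retract of $\mathfrak g$ as a filtered $\mathfrak h$-module. Under this hypothesis, Maurer--Cartan elements of $\mathfrak h$ which are gauge equivalent in $\mathfrak g$ are gauge equivalent in $\mathfrak h$ \cite[Theorem 1.7]{CPRW}.
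\end{proof}

\section{The PROP structure on chains}

In this section and the next, $d\ge2$, and we fix a map $K\to\A(M)$ as in Proposition \ref{factor}.

\subsection{Charts}

A chart is a possibly redundant system of linear equations for the diagonal, together with a rational structure.

\begin{definition}
Let $f$ be a reconnection of $\Sigma$ over $S$. A \emph{chart} for $f$ consists of the following data for each ghost $p$:
\begin{enumerate}
\item a smooth real vector bundle $W_p$ over $S$;
\item a bundle map $\delta_p\colon\R^{A_p}\to W_p$ whose kernel in each fibre is the line of constants;
\item a rational vector space $V_p$ of sections of $W_p\oplus\R^{B_p}$ which is spanned by a frame and contains
\[ \iota(x,y)=(\delta_px,\ y-\lambda_px)\qquad\text{for all }(x,y)\in\Q^{A_p}\oplus\Q^{B_p}. \]
\end{enumerate}
The kernel of $\iota$ is the line of constants. The \emph{excess} at $p$ is
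\[ \dim\operatorname{coker}\iota=\operatorname{rk}W_p-|A_p|+1. \]
\end{definition}

An isomorphism of charts is a family of isomorphisms of the $W_p$ which preserves $\delta_p$ and $V_p$. Put
\[ F_\Sigma(S)=\bigoplus_f\ \colim_{\text{charts for }f}\ \bigotimes_p\Theta(W_p), \]
and let $F_\Sigma$ be $\Sing$ of this presheaf.

We compose a chart for $f$ with a chart for $f'$ as follows, grouping the summands by the ghosts of $\Sigma'\Sigma$. Put
\[ W''=W\oplus W',\qquad\delta''=(\delta,\ \delta'\lambda). \]
The kernel of $\delta''$ consists of the vectors which are constant on each ghost of $\Sigma'\Sigma$. Let $V''$ be the image of $V\oplus V'$ under the surjection
\begin{gather*}
\kappa\colon(W\oplus\R^B)\oplus(W'\oplus\R^{B'})\longrightarrow W''\oplus\R^{B'},\\
\kappa(w,y,w',z)=(w,\ w'-\delta'y,\ z+\lambda'y).
\end{gather*}
The kernel of $\kappa$ is spanned by the sections $(\iota(0,y),\iota'(y,0))$ with $y\in\Q^B$. These lie in $V\oplus V'$, so $V''$ is spanned by a frame. Moreover $\kappa(\iota(x,0),\iota'(0,z))=\iota''(x,z)$. So the composite is a chart.

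Composition is associative. With a third chart $(W_3,\delta_3,\lambda_3)$, both bracketings send $(w,y,w',z,w_3,v)$ to
\[ \big(w,\ w'-\delta'y,\ w_3-\delta_3(z+\lambda'y),\ v+\lambda_3(z+\lambda'y)\big). \]
The identity has $W=0$ and $V=\Q^B$. Since $\Theta$ is monoidal and the colimit identifies isomorphic charts, the $F_\Sigma$ form a symmetric monoidal dg category $F$.

Pull back along the maps $\delta_p\otimes1\colon S\times N_\Sigma\to W_p\otimes TM$ and multiply over $p$. The product is supported on the zero section by condition (2). This defines a symmetric monoidal functor $F\to T^0$. It respects composition because $\bar f$ acts on normal bundles by $\lambda$.

Replacing $(W_p,V_p)$ by $(W_p\oplus H_\R,V_p\oplus H)$ makes $F_\Sigma$ a module over $\HH^{\otimes P}$. Similarly, $T^0_\Sigma$ is a module over $\A(M)^{\otimes P}$. In both categories composition is linear, provided we multiply the factors belonging to ghosts which are glued together. The functor $F\to T^0$ is linear over $\epsilon$.

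\begin{lemma}\label{free}
The part of $F_\Sigma$ of excess zero has homology $o(\R^A/\R^P)$. Multiplication by a cycle generating this line is a quasi-isomorphism $\HH^{\otimes P}\to F_\Sigma$, up to the degree shift.
\end{lemma}

\begin{proof}
Fix the excesses $b_p$. Fix abstract maps $\iota\colon\Q^{A_p}\oplus\Q^{B_p}\to V_p$ whose kernels are the constants and whose cokernels $H_p$ have dimension $b_p$. The group of automorphisms of $V_p$ fixing the image of $\iota$ pointwise is
\[ G_p=\Hom(H_p,\operatorname{im}\iota)\rtimes GL(H_p). \]
Put $G=\prod G_p$ and $W_p=(V_p/\iota\Q^{B_p})_\R$.

Let $X(S)$ be the set of pairs $(f,h)$, where $f$ is a reconnection and $h$ consists of smooth maps $h_p\colon S\to\Hom(V_p,\R^{B_p})$ with $h_p\iota(x,y)=y-\lambda_px$. The projection and $h_p$ together identify $(V_p)_\R$ with $W_p\oplus\R^{B_p}$. So such a pair is the same as a chart whose rational structure is identified with the fixed one. The groupoid of charts of excess $(b_p)$ is therefore equivalent to the action groupoid of $G$ on $X(S)$. The corresponding part of $F_\Sigma$ is the complex of $G$-coinvariants of
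\[ J=\Sing\Big(\Q[X]\otimes\bigotimes_p\Theta(W_p)\Big). \]

The presheaf $X$ is contractible, by Lemma \ref{contr} and linear interpolation of $h$. Hence $J$ is a resolution of $o(W)$. An element of $G$ fixing $h$ is determined by its action on $W$. So $G$ acts with finite stabilizers on pairs consisting of an element of $X(S)$ and unordered frames of the $W_p$. Thus $J$ is a projective resolution, and its coinvariants compute $H_*(G;o(W))$. In excess zero $G$ is trivial, which gives the first claim.

In general, multiplication by the generating cycle comes from a map of projective resolutions. It induces the map on homology given by the inclusion $\prod GL(H_p)\subset G$. The subgroup $\Hom(H_p,\operatorname{im}\iota)$ acts trivially on $o(W)$, and its $j$-th rational homology is its $j$-th exterior power. The central element $2\in GL(H_p)$ acts on this by $2^{-j}$, and trivially on $o(W)$. A central element acts trivially on group homology, so the rows $j>0$ of the Hochschild--Serre spectral sequence vanish. The inclusion is therefore a homology isomorphism.
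\end{proof}

\subsection{A resolution of $\D_d$}

The complexes
\[ F_\Sigma\otimes_{\widetilde\HH^{\otimes P}}K^{\otimes P} \]
again form a symmetric monoidal dg category. It maps to $T^0$ by means of $K\to\A(M)$.

Take the summand in which, for each $p$, the rank of $W_p$ plus the weight of the $p$-th factor $K$ equals $\dim H^1(\Sigma_p,A_p)$. Let $F^K_\Sigma$ be its truncation $t_{\le\chi_\Sigma d}$. By \eqref{ses}, the $F^K_\Sigma$ form a symmetric monoidal subcategory $F^K$.

\begin{lemma}\label{formal}
The homology of $F^K_\Sigma$ is concentrated in cohomological degree $\chi_\Sigma d$. There is a symmetric monoidal functor $\D_d\to H(F^K)$ which maps $o_\Sigma$ onto $H(F^K_\Sigma)$.
\end{lemma}

\begin{proof}
We have $\dim H^1(\Sigma_p,A_p)=|A_p|-1+b_1(\Sigma_p)$. Since $K$ is semifree, Lemma \ref{free} gives
\[ H(F^K_\Sigma)=o(\R^A/\R^P)\otimes\bigotimes_p\big(\text{weight }b_1(\Sigma_p)\text{ part of }\HH_0\big). \]
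This proves the first claim.

Suppose $d$ is even. Every line $o(W)$ then has a canonical generator. So does $H(F^K_\Sigma)$: take any chart of excess $(b_1(\Sigma_p))$, with frames and Thom cocycles. These generators are preserved by composition and disjoint union, and we match them.

Suppose $d$ is odd. Then $H(F^K_\Sigma)=0$ unless all ghosts are discs. In that case $H(F^K_\Sigma)=o_\Sigma$, because $H^1(\Sigma,A)=\R^A/\R^P$. We need only check composition when $\Sigma'\Sigma$ consists of discs. Then $\Sigma$ and $\Sigma'$ do too, and $\delta''=(\delta,\delta'\lambda)$ is a splitting of \eqref{ses}. So the two compositions agree.
\end{proof}

\begin{definition}
Let $\mathcal Q$ be the symmetric monoidal dg category with $\mathcal Q(A,B)=\bigoplus_\Sigma\mathcal Q_\Sigma$, where
\[ \mathcal Q_\Sigma=o_\Sigma\times_{H(F^K_\Sigma)}F^K_\Sigma\times_{T^0_\Sigma}T^{[0,1]}_\Sigma. \]
\end{definition}

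\begin{theorem}\label{exists}
There is an action of $\SD$ on $C_*(LM;\Q)$, with $\mathcal P=\Tot\mathcal Q$.
\end{theorem}

\begin{proof}
Both $F^K\to H(F^K)$ and \eqref{dnc} are surjective quasi-isomorphisms. Hence so is each $\mathcal Q_\Sigma\to o_\Sigma$. A trivial diagram has a unique reconnection, and the chart $W=0$ with the cochain $1$ lifts it to $\mathcal Q$. This gives a symmetric monoidal functor $\D^0\to\mathcal Q$. By Lemma \ref{tot}, $\Tot\mathcal Q\to\SD$ is a quasi-isomorphism.

Restrict the functor of Proposition \ref{local} along $\mathcal Q\to T^{[0,1]}\to T^1$, and let $\mathbf C$ be its totalization.

Cutting loops into pieces of prescribed lengths defines cosimplicial maps
\[ \cut\colon\Delta^\n\times LM^k\longrightarrow L_\n. \]
Let $\mu_\n$ be the shuffle fundamental chain of $\Delta^\n$. Then
\[ \sigma\longmapsto\big(\cut_\#(\mu_\n\times\sigma)\big)_\n \]
is a chain map $C_*(LM^k)\to\mathbf C(k)$ which commutes with permutations and cross products. Its component $\n=\z$ is a quasi-isomorphism by Lemma \ref{cap}. So it is a quasi-isomorphism by Lemma \ref{tot}(2).
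\end{proof}

\section{The induced operations}

Fix a Thom cocycle on the deformation to the normal cone of the diagonal $M\subset M^2$. Let $\tau\in\A(M^2|M)$ be its restriction to $t=1$.

Let $c$ be a cell of $\sd(k,\ell)$, given by a diagram $\Sigma\colon\n\to\z$, and let $\Gamma$ be a chord presentation of $\Sigma$. Let $\tau_\Gamma$ be the product, over the chords, of the pullbacks of $\tau$ under evaluation at the two endpoints. The \emph{Poirier--Rounds formula} is
\[ \mathcal{ST}(\Gamma,\sigma)=(f_\Gamma)_\#\big(\tau_\Gamma\cdot\cut_\#(\mu_\n\times\sigma)\big). \]
This is the construction of \cite[\S2]{PR}, with the cap product taken as in Lemma \ref{cap}. It has values in $C(L_\z)$, which is chain homotopy equivalent to $C_*(LM^\ell)$.

Let $Y$ be a simplicial subset of $\D(\bullet,\z)$. An operation is \emph{carried by} $Y$ if it is a finite sum of maps $\sigma\mapsto a\,\cut_\#(\mu_{\n'}\times\sigma)$, where $a\in T^1_{\Sigma'}$ and $\Sigma'\colon\n'\to\z$ lies in $Y$. Such an operation vanishes on chains of loops which satisfy the incidence conditions of no point of $Y$. We write $\partial c$ for the subset generated by the proper faces of $c$.

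\begin{theorem}\label{cells}
Choose a chord presentation $\Gamma_c$ for each cell $c$, and use it to trivialize $o$ on $c$. The action of Theorem \ref{exists} is represented by a chain map
\[ \ST\colon\mathcal C_*\big(\sd(k,\ell);o\big)\otimes C_*(LM^k)\longrightarrow C(L_\z) \]
such that $\ST(c,-)-\mathcal{ST}(\Gamma_c,-)$ is carried by $\partial c$ for every $c$.
\end{theorem}

\begin{proof}
For $Y$ as above, let $\mathcal N(Y)$ be the normalized total complex of $\n\mapsto\bigoplus_{\Sigma\in Y_\n}\mathcal Q_\Sigma$. The map $\mathcal N(Y)\to\mathcal C_*(Y;o)$ is surjective with acyclic kernel. Write $\mathcal N$ for the case where $Y$ is everything. This is the component $\m=\z$ of $\mathcal P(k,\ell)$. The action followed by $\mathbf C(\ell)\to C(L_\z)$ factors through $\mathcal N$. So any chain section $j$ of $\mathcal N\to\mathcal C_*(\sd;o)$ yields a chain map representing the action.

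The reconnection $f_{\Gamma_c}$ has a chart in which $W=\R^E$, the map $\delta$ is the coboundary of the chord graph, and $V=\Q^E\oplus\Q^B$. Equip it with the standard frame, and with the product over $E$ of the Thom cocycle at $t=0$. Together with the corresponding product over $[0,1]$, this gives a cycle $u_c\in\mathcal Q_\Sigma$. It lifts the generator of $o_\Sigma$, and it acts by $\mathcal{ST}(\Gamma_c,-)$.

We construct $j$ by induction on dimension, with $j(c)-u_c\in\mathcal N(\partial c)$. Given $j$ on cells of lower dimension, consider the boundary of $u_c$ minus the value of $j$ on the cellular boundary of $c$. This is a cycle in the kernel of $\mathcal N(\partial c)\to\mathcal C_*(\partial c;o)$. It is therefore the boundary of some $w$ in that kernel. Put $j(c)=u_c-w$.
\end{proof}

\begin{example}
Let $c$ be the $1$-cell of $\sd(1,2)$ with a single chord from the base point to a moving point, and with both outputs marked at the chord. At each end of $c$ one output is constant. Work modulo chains in a neighborhood of $M\times LM\cup LM\times M$. The correction terms then vanish, and $c$ acts by capping with the Thom class and cutting. This is the description of the Goresky--Hingston coproduct in \cite{HW}.
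\end{example}

\begin{prop}\label{geometric}
The action of Theorem \ref{exists} is geometric.
\end{prop}

\begin{proof}
Rational Borel homology for a finite group is the space of coinvariants of homology, so we may take $G$ trivial. Let the chord diagram $x$ be the interior point $y\in\Delta^\n$ of a cell $c$, and let $v\colon\z\to\n$ be a vertex of $\Delta^\n$. The cycle $u_c\circ v\in\mathcal N$ represents the class of $x$. It acts by
\[ \sigma\longmapsto(f_\Gamma)_\#\big(\tau_\Gamma\cdot\cut(v,-)_\#\sigma\big),\qquad\Gamma=\Gamma_c. \]
Up to homotopy we may replace $v$ by $y$.

Since the ghosts are discs, the chords form a forest. So $\tau_\Gamma$ represents the Thom class of $M^P\subset M^A$. The map $f_\Gamma\circ\cut(y,-)$ extends the output map of $Z_x$ to a neighborhood. By Lemma \ref{cap}, the induced operation is that of Cohen and Godin.
\end{proof}

\section{The obstruction at a prime}

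\begin{theorem}\label{no}
Let $d\ge1$, and suppose that a prime $q$ is not invertible in $R$. Then there is no geometric action of $\SD$ on $C_*(LM;R)$.
\end{theorem}

\begin{proof}
Take $k=\ell=q$, with inputs and outputs indexed by $G=\Z/q$. Let $G$ translate both sets of indices. We construct two $G$-fixed chord diagrams. In both, the $i$-th output is marked at the base point of the $i$-th circle. All other ghosts are attached at angles in $(0,1)$, and are of two kinds.
\begin{itemize}
\item A \emph{star} of sign $\pm$ is a disc attached to all $q$ circles at the same angle. An output arriving on circle $i$ leaves on circle $i\pm1$.
\item A \emph{handle} is a pair of chords on one circle whose four endpoints are consecutive and interlaced. An output arriving at the first endpoint runs through the three intermediate arcs and leaves from the last.
\end{itemize}
Let $x_0$ have $2q+2$ stars of alternating signs. Let $x_1$ have two stars of opposite signs and $q-1$ handles on each circle, placed at the same angles on all circles. In each diagram the signs sum to zero, so there are exactly $q$ outputs, one through each base point.

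Let $\varrho$ be the real regular representation of $G$, and put $\bar\varrho=\varrho/\R$. The representation $H^1(\Sigma,A)=\R^A/\R^P$ is
\[ U_0=(2q+2)\,\bar\varrho\quad\text{for }x_0,\qquad U_1=2\bar\varrho\oplus2(q-1)\,\varrho\quad\text{for }x_1. \]
Both have dimension $\chi=2(q^2-1)$. Both are doubles of representations, so $G$ preserves their orientations.

\emph{The two diagrams act in the same way.} In either diagram, move all the angles linearly to $\frac12$. This is a path of $G$-fixed points of $\sd(q,q)$. At its end, apart from the discs carrying the markings, there is a single ghost, attached once to each circle. Each output contains exactly one marking, so this ghost has exactly $q$ boundary circles, each carrying one interval. Its genus is determined by $\chi$. The two paths therefore end at the same point.

It follows that $x_0$ and $x_1$ define the same morphism $R\to\mathcal P(q,q)$ in the derived category of $R[G]$, up to sign. For a geometric action this forces $\mu^G_{x_0}=\pm\mu^G_{x_1}$.

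\emph{Their Cohen--Godin operations differ.} Fix $m\in M$. The $q$-tuple of constant loops at $m$ is a $G$-fixed point of $LM^q$. Consider the composite
\[ H_{\chi d+1}(G;R)\longrightarrow H^G_{\chi d+1}(LM^q)\xrightarrow{\ \mu^G_{x_i}\ }H^G_1(LM^q)\longrightarrow H_1(G;R)=R/qR, \]
where the outer maps come from this fixed point and from the projection to a point. By naturality, the composite is the cap product with the restriction of the Thom class to the fixed point. That restriction is the Euler class of the representation $U_i\otimes T_mM$.

For $i=1$ this representation has a nonzero fixed vector, so the composite is zero. For $i=0$ the group acts freely on the unit sphere, with quotient of dimension $\chi d-1$. By the Gysin sequence, the composite is then an isomorphism. Since $R/qR\ne0$, this is a contradiction.
\end{proof}

\begin{remark}
The argument uses the symmetric group actions, but not gluing. It therefore applies equally to properad actions. For $q=2$, the points $x_0$ and $x_1$ are ordinary string diagrams of type $(2,2,2)$, each with six disjoint chords.
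\end{remark}

\begin{proof}[Proof of the main theorem]
If $R$ is not a $\Q$-algebra, then some prime is not invertible in $R$, and Theorem \ref{no} applies. If $R$ is a $\Q$-algebra, tensor the action of Theorem \ref{exists} with $R$. The map from $\mathcal P\otimes R$ to the PROP $\SD$ over $R$ is a quasi-isomorphism by Lemma \ref{tot}(3). Proposition \ref{geometric} and Theorem \ref{cells} give the stated properties.
\end{proof}

\end{document}
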